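\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\DeclareMathOperator{\tr}{tr}
\newcommand{\Hilbert}{\mathcal{H}}
\newcommand{\Loc}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}

\title{All Werner States of Sufficiently High Dimension\\ Are Bell Local}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider two quantum systems of dimension $d$ in a Werner state, for instance a mixture of the antisymmetric state, with weight $\eta$, and white noise. Werner showed in 1989 that projective measurements on this state have a local hidden variable model if $\eta\leq 1-1/d$. It was recently shown that the same is true for general measurements (POVMs). Above $1-1/d$ the state is steerable, and for every $d\geq 3$ it has remained open whether it violates a Bell inequality for some $\eta\leq 1$. We answer this question for all but finitely many $d$: if $d$ exceeds an absolute constant, then every Werner state, including the antisymmetric state, has an exact local model for all POVMs. More generally, let $\rho$ be a density matrix on a separable Hilbert space whose largest eigenvalue is below an absolute constant, and let $F$ be the swap operator. Then the states proportional to $(\rho\otimes\rho)(I-\lambda F)$, $|\lambda|\leq 1$, are Bell local. These include the thermal states of two identical systems with exchange interaction. The proof rests on a typicality estimate for a Gaussian hidden variable which can be summed over arbitrarily many components. We also show that antisymmetric states of three parties are nonlocal in every dimension.
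\end{abstract}

\section{Introduction}

We consider two distant observers, Alice and Bob, who each measure one half of an entangled state, and we ask whether shared classical randomness can reproduce their results. Werner \cite{Wer89} discovered that this is possible for some entangled mixed states. His examples later led to the notions of \textit{hidden nonlocality} \cite{Pop95} and, in its modern form, \textit{steering} \cite{WJD07}. They remain the standard test case for the relation between entanglement and \textit{Bell nonlocality}, see the reviews \cite{ADA14,BCPSW14}.

It is nevertheless unknown which Werner states are nonlocal. The purpose of this paper is to show that in high dimension none of them is. One of our estimates has an analog in the study of typical pure states in quantum statistical mechanics \cite{Vog24}.

\subsection{Local Models for Werner States}

Let $F$ be the operator that swaps the two factors of $\C^d\otimes\C^d$. The Werner states are
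\begin{align}
W_d(\eta)=\eta\,\frac{I-F}{d(d-1)}+(1-\eta)\,\frac{I}{d^2},\qquad -\frac{d-1}{d+1}\leq\eta\leq 1 .
\end{align}
They are entangled for $\eta>1/(d+1)$, and $W_d(1)$ is called the \textit{antisymmetric state}. Werner \cite{Wer89} gave a local model for projective measurements in the range
\begin{align}
\eta\leq 1-\frac1d .\label{eq: Werner range}
\end{align}
Barrett \cite{Bar02} found a model for all positive operator-valued measures (POVMs) in a smaller range, which Nguyen and G\"uhne \cite{NG20} enlarged. The whole range \eqref{eq: Werner range} was reached for POVMs by Zhang and Chitambar \cite{ZC24} and Renner \cite{Ren24} when $d=2$, and very recently by Zhang and Chen \cite{ZC26} for every $d$.

In all of these models the hidden variable is a quantum state to which Bob applies the Born rule. No model of this kind exists outside \eqref{eq: Werner range}, that is, the remaining Werner states are steerable \cite{WJD07}.

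\subsection{Beyond the Steering Threshold}

For $d=2$ much is known about the remaining range. The state violates the CHSH inequality for $\eta>1/\sqrt2$, and its threshold for projective measurements is the inverse of the Grothendieck constant of order three \cite{AGT06,HQVNB17}. Gisin asked for a Bell inequality that detects more Werner states than the CHSH inequality, or for a proof that there is none \cite[Section III.A, Question 3]{Gis07}, see also \cite{OQP19}. For $d=2$ such an inequality was found by V\'ertesi \cite{Ver08}.

For $d\geq3$, to our knowledge, no Bell inequality is known that a single copy of a Werner state violates, and no local model is known outside \eqref{eq: Werner range}, even for projective measurements. The results that cover larger $\eta$ limit the number of measurement settings. For example, symmetric extensions exclude a violation if one party has fewer than $d$ settings \cite{TDS03}; see \cite{Lou26,CM26} for recent results of this type. On the other hand, Popescu \cite{Pop95} showed that local filters reveal nonlocality in Werner states, and a suitable pair of filters turns $W_d(1)$ into a perfect singlet. This leaves the following question:
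\begin{quote}
For a given $d\geq 3$, does some Werner state violate a Bell inequality?
\end{quote}

\subsection{Brief Discussion of the Main Result}

We prove that the answer is no for all $d\geq 10^{16}$, with arbitrary POVMs and any number of settings and outcomes. In these dimensions the range \eqref{eq: Werner range} therefore extends to the whole family, and Gisin's question has a negative answer. We have not optimized the constant, and we do not decide the question for $3\leq d<10^{16}$.

The symmetry of Werner states is not needed. For a density matrix $\rho$ on a separable Hilbert space which is not pure, and for $\lambda\in[-1,1]$, let
\begin{align}
\omega_{\rho,\lambda}:=\frac{(\rho\otimes\rho)(I-\lambda F)}{1-\lambda\tr\rho^2}.\label{eq: omega}
\end{align}
For $\rho=I/d$ this is $W_d(\eta)$ with $\eta=\lambda(d-1)/(d-\lambda)$. We show that $\omega_{\rho,\lambda}$ is Bell local whenever the largest eigenvalue $\|\rho\|$ is small enough.

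Smallness of $\|\rho\|$ is also the condition under which Vogel \cite{Vog24}, building on \cite{Rei08,TTV25}, proved normal typicality for Gaussian adjusted projected (GAP) measures \cite{JRW94,GLTZ06}. Her key step is a variance bound that can be summed over all pairs of energy eigenspaces at no cost in their number. A similar bound holds for the hidden variable. Each measurement determines a real density matrix of small norm, and for a Gaussian hidden variable the total weight given to the outcomes is then nearly deterministic. This remains true, with the same bound, if the weights carry vector coefficients with any number of components. We need the estimate for nonlinear weights and with exponential tails, so we prove it separately (Lemma~\ref{lem: typicality}).

Typicality by itself gives only an approximate model, and that is not enough. In the antisymmetric state Alice and Bob never obtain the same rank-one outcome. Its correlations thus lie on a face of the no-signalling polytope, and there is no noise in which an error could be hidden. The vector-valued estimate is what allows us to remove the error exactly while keeping all of these zeros.

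Two further ingredients come from earlier work. Our starting point is a Gaussian version of the detection-loophole model of Gisin and Gisin \cite{GG99}, see also \cite{DLR05}. The use of Grothendieck's inequality to produce local models follows \cite{AGT06} and, for general no-signalling distributions, \cite{DKLR11}.

\subsection{Structure of the Paper}

Section~\ref{sec: background} fixes the notation and quotes the inequalities we rely on. Section~\ref{sec: main} contains the results, some remarks and an outline of the argument. The proofs occupy Section~\ref{sec: proof}, and Section~\ref{sec: conclusion} is a short summary.

\section{Background and Mathematical Setup\label{sec: background}}

We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of a real Hilbert space, and $x_+=\max\{x,0\}$. All Hilbert spaces are separable, and $\log$ is the natural logarithm.

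\paragraph{Bell locality.}
A POVM is a finite family $(M_a)_{a\in A}$ of positive operators with sum $I$. Suppose that Alice and Bob each choose among finitely many POVMs. A \textit{deterministic strategy} selects one outcome for each POVM of each party. A state $\omega$ is \textit{Bell local} if, for all such finite collections, the probabilities $\tr(\omega\, M_a\otimes M'_b)$ are those of a convex combination of deterministic strategies. Equivalently, $\omega$ violates no Bell inequality. The definition for three parties is analogous.

\paragraph{Spread ensembles.}
An \textit{ensemble} in $\R^N$ is a finite family $(\mu_a,u_a)_{a\in A}$ of weights $\mu_a>0$ with sum $1$ and unit vectors $u_a$. For $n>0$ we call it \textit{$n$-spread} if
\begin{align}
\sum_{a\in A}\mu_a u_a=0\qquad\text{and}\qquad \sum_{a\in A}\mu_a\langle u_a,w\rangle^2\leq\frac{|w|^2}{n}\quad\text{for all }w\in\R^N.\label{eq: spread}
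\end{align}
The second condition says that the real density matrix $\sum_a\mu_a u_au_a^{\mathsf T}$ has norm at most $1/n$. In particular $N\geq n$. For vectors $\xi_a$ in any real Hilbert space it implies
\begin{align}
\Bigl|\sum_{a\in A}\mu_a\,\xi_a\otimes u_a\Bigr|^2\leq\frac1n\sum_{a\in A}\mu_a|\xi_a|^2.\label{eq: Bessel}
\end{align}
For scalars $\xi_a$ this follows by pairing with a unit vector $w$ and using the Cauchy--Schwarz inequality. The general case is the sum over components.

\paragraph{Kernels.}
Fix finitely many ensembles $(\mu_a,u_a)_{a\in A}$ for Alice and finitely many ensembles $(\nu_b,v_b)_{b\in B}$ for Bob. We take the index sets to be disjoint and call them \textit{settings}. Whenever $a$ and $A$ appear together, $A$ is the setting that contains $a$, and likewise for $b$ and $B$.

A \textit{kernel} is a real matrix $k=(k_{ab})$, where $a$ runs through all outcomes of all of Alice's settings and $b$ through all of Bob's. \textit{Products and powers of kernels are taken entrywise.} A family $(r_a)$ of numbers or vectors is \textit{balanced} if
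\begin{align}
\bar r_A:=\sum_{a\in A}\mu_a r_a
\end{align}
does not depend on $A$. For Bob we use the weights $\nu_b$. A kernel is \textit{no-signalling} if all of its rows and columns are balanced.

\paragraph{The local cone.}
Let $\Loc$ be the set of finite sums of kernels $r_ar'_b$, where $(r_a)$ and $(r'_b)$ are nonnegative and balanced. For such a family $r\neq0$, the numbers $\mu_ar_a$ form, up to one common factor, a probability distribution on each setting. Hence $\Loc$ is the convex cone generated by the finitely many deterministic strategies, and it is closed. If $k\in\Loc$ and $\sum_{a\in A,b\in B}\mu_a\nu_bk_{ab}=1$, then the numbers $\mu_a\nu_bk_{ab}$ are the probabilities of a convex combination of deterministic strategies.

\paragraph{Grothendieck's inequality.}
The factorization norm of a kernel is
\begin{align}
\gamma(k):=\inf\Bigl\{\max_a|\alpha_a|\,\max_b|\beta_b| \;:\; k_{ab}=\langle\alpha_a,\beta_b\rangle\Bigr\},
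\end{align}
where the vectors lie in an arbitrary real Hilbert space. It is a norm, it dominates $\max_{a,b}|k_{ab}|$, and taking tensor products shows that $\gamma(kk')\leq\gamma(k)\gamma(k')$. The real Grothendieck constant is less than $2$ \cite{Kri79}. Thus, if $\gamma(k)\leq1$, then $k/2$ is a convex combination of kernels $\varepsilon_a\varepsilon'_b$ with $\varepsilon_a,\varepsilon_b'\in\{\pm1\}$.

\paragraph{Gaussian inequalities.}
Let $G$ be a standard Gaussian vector in $\R^N$ and $Z$ a standard Gaussian number. For an $n$-spread ensemble and measurable functions $h_a\geq0$,
\begin{align}
\E\prod_{a\in A}h_a(\langle u_a,G\rangle)^{n\mu_a}\leq\prod_{a\in A}\bigl(\E\, h_a(Z)\bigr)^{n\mu_a}.\label{eq: BL}
\end{align}
This is a form of the geometric Brascamp--Lieb inequality \cite{BL76,Bal89}, see also \cite{CDP15}. That inequality states that $\int_{\R^N}\prod_j h_j(\langle u_j,x\rangle)^{c_j}dx\leq\prod_j(\int_\R h_j)^{c_j}$ for unit vectors $u_j$ and $c_j>0$ with $\sum_jc_ju_ju_j^{\mathsf T}=I$. To obtain \eqref{eq: BL}, complete $\sum_an\mu_au_au_a^{\mathsf T}\leq I$ to the identity with further vectors, assign the function $1$ to these, and multiply every function by the standard Gaussian density.

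We also use that a function $h$ with Lipschitz constant $\ell$ satisfies \cite[Theorem 5.5]{BLM13}
\begin{align}
\E\, e^{s(h(Z)-\E h(Z))}\leq e^{\ell^2s^2/2}\qquad\text{for all }s\in\R.\label{eq: Lipschitz}
\end{align}

\section{Main Result\label{sec: main}}

\subsection{Statement}

\begin{thm}[Bell locality]\label{thm: main}
Let $\rho$ be a density matrix on a separable Hilbert space $\Hilbert$ with $\|\rho\|\leq10^{-16}$, and let $\lambda\in[-1,1]$. Then the state $\omega_{\rho,\lambda}$ on $\Hilbert\otimes\Hilbert$ defined in \eqref{eq: omega} is Bell local. In particular, every Werner state of local dimension $d\geq10^{16}$ is Bell local.
\end{thm}

The corresponding statement for three parties fails in every dimension.

\begin{thm}[Three parties]\label{thm: three}
Let $d\geq3$. No state on $\C^d\otimes\C^d\otimes\C^d$ that is supported on the totally antisymmetric subspace is Bell local.
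\end{thm}

\subsection{Discussion}

\begin{rmk}{\it The critical dimension.}
The state $W_{d+1}(1)$ is the average of the antisymmetric states of the $d+1$ coordinate hyperplanes of $\C^{d+1}$, and the compression of a POVM to a subspace is again a POVM. So if $W_d(1)$ is Bell local, then so is $W_{d+1}(1)$. Moreover, every Werner state is a mixture of $W_d(1)$ and a separable state. Theorem~\ref{thm: main} therefore shows that there is a finite $d_*$ such that nonlocal Werner states exist exactly in the dimensions $2\leq d<d_*$. We know only that $3\leq d_*\leq10^{16}$. The upper bound is exceeded by $54$ qubits on each side.
\hfill$\diamond$
\end{rmk}

\begin{rmk}{\it Thermal states.}
Couple two copies of a system with Hamiltonian $H$ by an exchange interaction, so that the total Hamiltonian is $H\otimes I+I\otimes H+JF$. The Gibbs state at inverse temperature $\beta$ is $\omega_{\rho,\lambda}$ with $\rho=e^{-\beta H}/\tr e^{-\beta H}$ and $\lambda=\tanh(\beta J)$. If $\|\rho\|\leq 10^{-16}$, it is Bell local for every coupling strength $J$.
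\hfill$\diamond$
\end{rmk}

\begin{rmk}{\it Assumption on $\rho$.}
A large rank of $\rho$ would not suffice. If $\rho$ has rank two, then $\omega_{\rho,1}$ is a singlet, and its CHSH violation persists under small perturbations of $\rho$.
\hfill$\diamond$
\end{rmk}

\begin{rmk}{\it One model for all measurements.}
The deterministic strategies for all POVMs at once form a product of finite sets, which is compact. By Theorem~\ref{thm: main}, the Radon probability measures on this space that reproduce a given finite collection of POVMs form a nonempty weak-$*$ compact set. These sets have the finite intersection property, so a single measure reproduces all POVMs.
\hfill$\diamond$
\end{rmk}

\begin{rmk}{\it Filters and additional parties.}
Theorem~\ref{thm: main} concerns one copy of the state and one measurement per party. If both parties first project $W_d(1)$ onto the same two-dimensional subspace, they obtain a singlet. For large $d$ the antisymmetric state thus has genuine hidden nonlocality in the sense of \cite{HQBB13}.

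The maximally mixed state on the antisymmetric subspace of three parties has $W_d(1)$ as each of its two-party marginals. For large $d$ these are all local, and yet the proof of Theorem~\ref{thm: three} uses only two-party probabilities. For $d=3$ the state in Theorem~\ref{thm: three} is pure and its nonlocality is known, see e.g.\ \cite{Cab02}.
\hfill$\diamond$
\end{rmk}

\subsection{Outline of the Proof}

We first reduce Theorem~\ref{thm: main} to $\lambda=1$ and to density matrices of bounded rank. Rank-one POVMs then become spread ensembles, and the quantum probabilities take the form $\mu_a\nu_bT_{ab}$ with
\begin{align}
T_{ab}:=1-\langle u_a,v_b\rangle .\label{eq: T}
\end{align}
Proposition~\ref{prop: main} states that $T\in\Loc$.

The hidden variable is a Gaussian vector $G$. Alice only reports outcomes with $\langle u_a,G\rangle>0$ and Bob only outcomes with $\langle v_b,G\rangle<0$, which accounts for the zeros of $T$. There are explicit weights on these half-spaces whose correlation is exactly $T$, but their totals differ from $1$. In the construction of GAP measures, the effect of such a normalization is undone by adjusting the Gaussian measure. Here the adjustment would depend on the settings, which a local model does not allow. We instead normalize by changing only the weights of outcomes at some distance from the hyperplane $G^\perp$. This gives a local kernel $L$, and $L$ is close to $T$ by typicality.

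To correct an error $k$, we write
\begin{align}
k_{ab}=\langle u_a,v_b\rangle\, k_{ab}+T_{ab}\,k_{ab}.
\end{align}
Both terms are correlations of vector-valued weights supported on the two half-spaces. These weights are almost balanced, by \eqref{eq: Bessel} for the first term and by the typicality estimate for the second. We balance them exactly, again away from the hyperplane, and Grothendieck's inequality turns them into a local correction of $L$. The new error is smaller by a fixed factor, so the procedure can be iterated. Atypical values of $G$ are harmless because contributions that keep a distance from the hyperplane can be divided by $T$.

\section{Proofs\label{sec: proof}}

In Section~\ref{subsec: main} we derive Theorem~\ref{thm: main} from Proposition~\ref{prop: main}. The proposition is proved in Section~\ref{subsec: prop} by means of four lemmas, whose proofs follow in Sections~\ref{subsec: lem1} and~\ref{subsec: lem234}. Section~\ref{subsec: three}, on Theorem~\ref{thm: three}, is independent of the rest.

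\subsection{Proof of Theorem~\ref{thm: main}\label{subsec: main}}

\begin{prop}\label{prop: main}
Let $N\geq2$ and $n\geq3\cdot10^{12}\log N$. If all ensembles of Alice and Bob are $n$-spread ensembles in $\R^N$, then the kernel $T$ in \eqref{eq: T} belongs to $\Loc$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
\textit{Step 1: Reduction to $\lambda=1$.}
Let $\Psi$ be a centered complex Gaussian vector in $\Hilbert$ with covariance $\rho$. Wick's formula gives
\begin{align}
(\rho\otimes\rho)(I+F)=\E\,|\Psi\rangle\langle\Psi|\otimes|\Psi\rangle\langle\Psi| ,
\end{align}
so $\omega_{\rho,-1}$ is separable and hence Bell local. Every $\omega_{\rho,\lambda}$ is a convex combination of $\omega_{\rho,-1}$ and $\omega_{\rho,1}$. It remains to treat $\lambda=1$.

\medskip
\textit{Step 2: Reduction to bounded rank.}
By Bertrand's postulate there is a prime $q$ with $5\cdot10^{15}\leq q\leq10^{16}$. Write $\rho=\sum_ip_i|i\rangle\langle i|$ and divide $[0,1)$ into consecutive half-open intervals $J_i$ of lengths $p_i\leq1/q$.

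We use a variant of the standard construction of pairwise independent random variables \cite{Jof74}. Let $c_0,c_1$ be uniform on $\{0,\dots,q-1\}$ and let $\vartheta_0,\dots,\vartheta_{q-1}$ be uniform on $[0,1)$, all independent. The points
\begin{align}
w_z:=\frac{\bigl((z^2+c_1z+c_0)\bmod q\bigr)+\vartheta_z}{q},\qquad z=0,\dots,q-1,
\end{align}
are pairwise independent and uniform on $[0,1)$. Define $i(z)$ by $w_z\in J_{i(z)}$ and put
\begin{align}
\sigma:=\frac1q\sum_{z=0}^{q-1}|i(z)\rangle\langle i(z)| .
\end{align}
A monic quadratic polynomial modulo $q$ takes each value at most twice, and each $J_i$ meets at most two of the intervals $[l/q,(l+1)/q)$. Therefore $\sigma$ always has rank at most $q$ and norm at most $4/q$. The terms of $\sigma\otimes\sigma$ with equal $z$ are annihilated by $I-F$, so pairwise independence gives
\begin{align}
\E\,(\sigma\otimes\sigma)(I-F)=\frac{q-1}{q}\,(\rho\otimes\rho)(I-F).
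\end{align}
Thus $\omega_{\rho,1}$ is a countable convex combination of states $\omega_{\sigma,1}$, and it suffices to show that each of these is Bell local.

\medskip
\textit{Step 3: From POVMs to ensembles.}
Fix $\sigma$. After compressing the POVMs to its range, we may assume that $\sigma$ is invertible on $\C^d$ with $2\leq d\leq q$. We may also assume that all POVM elements have rank one, since every POVM arises from such a POVM by merging outcomes.

Let $\kappa:=1-\tr\sigma^2\geq1-\|\sigma\|$, and define on Hermitian matrices the symmetric bilinear form
\begin{align}
[W,W']:=\frac{\tr W\,\tr W'-\tr(WW')}{\kappa}.
\end{align}
Then $[\sigma,\sigma]=1$. The space $\mathcal V:=\{W:[W,\sigma]=0\}=\{W:\tr W=\tr(\sigma W)\}$ has real dimension $N=d^2-1$. For $W\in\mathcal V$ we have $(\tr W)^2\leq\tr\sigma^2\,\tr W^2$, and hence $-[W,W]\geq\tr W^2$. So $\langle W,W'\rangle:=-[W,W']$ is an inner product on $\mathcal V$.

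For a POVM $(M_a)_{a\in A}$ of Alice put
\begin{align}
\sigma_a:=\sqrt\sigma M_a\sqrt\sigma,\qquad \mu_a:=[\sigma_a,\sigma]\geq\frac{1-\|\sigma\|}{\kappa}\tr\sigma_a>0,\qquad u_a:=\frac{\sigma_a}{\mu_a}-\sigma\in\mathcal V .
\end{align}
Define $\sigma'_b,\nu_b,v_b$ from Bob's POVMs in the same way. Then
\begin{align}
\tr(\omega_{\sigma,1}\,M_a\otimes M'_b)=[\sigma_a,\sigma'_b]=\mu_a\nu_b\bigl(1-\langle u_a,v_b\rangle\bigr).
\end{align}
Since $\sigma_a$ has rank one, $[\sigma_a,\sigma_a]=0$, which means $|u_a|=1$. From $\sum_{a\in A}\sigma_a=\sigma$ we get $\sum_{a\in A}\mu_a=1$ and $\sum_{a\in A}\mu_au_a=0$.

Let $W\in\mathcal V$ and $\widetilde W:=W-\tr(\sigma W)I$. Then $\mu_a\langle u_a,W\rangle=\tr(\sigma_a\widetilde W)/\kappa$. Using $(\tr\sigma_a\widetilde W)^2\leq\tr\sigma_a\,\tr(\sigma_a\widetilde W^2)$ and $\tr(\sigma\widetilde W^2)\leq\tr(\sigma W^2)\leq\|\sigma\|\tr W^2$, we find
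\begin{align}
\sum_{a\in A}\mu_a\langle u_a,W\rangle^2\leq\frac{\tr(\sigma\widetilde W^2)}{\kappa(1-\|\sigma\|)}\leq\frac{\|\sigma\|}{(1-\|\sigma\|)^2}\,\langle W,W\rangle\leq\frac5q\,\langle W,W\rangle .
\end{align}
All ensembles are therefore $n$-spread with $n=q/5\geq10^{15}$. As $3\leq N\leq10^{32}$, we have $3\cdot10^{12}\log N<3\cdot10^{14}\leq n$, and Proposition~\ref{prop: main} completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop: main}\label{subsec: prop}}

Let $G$ be a standard Gaussian vector in $\R^N$, and define
\begin{align}
\phi(x):=\sqrt{2\pi}\,x_+,\qquad \chi(x):=2\cdot\one\{x>0\}.
\end{align}
Then $\E\phi(Z)=\E\chi(Z)=1$, $\E\phi(Z)^2=\pi$ and $\E\chi(Z)^2=2$. Part (a) of the next lemma is the typicality estimate. Its bound depends neither on the number of outcomes nor on the dimension of the space containing the $\alpha_a$.

\begin{lemma}\label{lem: typicality}
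Let $(\mu_a,u_a)_{a\in A}$ be an $n$-spread ensemble and $x_a:=\langle u_a,G\rangle$.
\begin{enumerate}
\item[(a)] Let $h\in\{\phi,\chi\}$ and let $\alpha_a$ be deterministic vectors in a real Hilbert space with $|\alpha_a|\leq1$. Then for all $t>0$,
\begin{align}
\PP\Bigl\{\Bigl|\sum_{a\in A}\mu_a\bigl(h(x_a)-1\bigr)\alpha_a\Bigr|>t\Bigr\}\leq\sqrt2\,\exp\Bigl(-\frac{nt^2}{8\pi}\Bigr).
\end{align}
\item[(b)] $\PP\bigl\{\sum_{a\in A}\mu_ax_a^2>4\bigr\}\leq e^{-n/2}$.
\item[(c)] For $0<s\leq1$, \ $\PP\bigl\{\sum_{a\in A}\mu_a\one\{|x_a|<s\}>1/4\bigr\}\leq(16s)^{n/4}$.
\end{enumerate}
\end{lemma}

From now on we assume the hypotheses of Proposition~\ref{prop: main} and fix $t:=2\cdot10^{-5}$. Then
\begin{align}
N\geq n\geq2\cdot10^{12},\qquad \sqrt2\,e^{-nt^2/(8\pi)}\leq2N^{-47},\qquad e^{-n/2}\leq N^{-47}.\label{eq: numbers}
\end{align}
We call an event \textit{rare} if its probability is at most $N^{-40}$. A \textit{random vector} is a measurable function $\xi$ of $G$ with values in a real Hilbert space, and $\|\xi\|_2:=(\E|\xi|^2)^{1/2}$. Pointwise statements are meant almost surely.

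\paragraph{The unnormalized weights.}
Put
\begin{align}
x_a:=\langle u_a,G\rangle,\qquad y_b:=-\langle v_b,G\rangle,\qquad \phi_a:=\phi(x_a),\qquad\chi_b:=\chi(y_b).
\end{align}
The ensembles $(\nu_b,-v_b)_{b\in B}$ are $n$-spread, so Lemma~\ref{lem: typicality} also applies to the $y_b$. By symmetry, $\E(|x_a|\one\{y_b>0\})=1/\sqrt{2\pi}$. Conditioning on $y_b$ gives $\E(x_a\one\{y_b>0\})=-\langle u_a,v_b\rangle/\sqrt{2\pi}$. Since $2x_+=|x|+x$, we obtain the identity behind the model of \cite{GG99},
\begin{align}
\E\,\phi_a\chi_b=T_{ab}.\label{eq: GG}
\end{align}

\paragraph{The normalized weights.}
For each setting $A$ of Alice let
\begin{align}
m_A:=\max\Bigl\{s\in[0,1]:\sum_{a\in A}\mu_a\one\{|x_a|<s\}\leq\frac14\Bigr\},\qquad R_A:=\frac{6|G|}{m_A}.
\end{align}
The maximum exists by left continuity, and it is positive because no $x_a$ vanishes. We call the outcome $a$ \textit{deep} if $x_a>m_A/6=|G|/R_A$. Let
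\begin{align}
S_A:=\sum_{a\in A\text{ not deep}}\mu_a\phi_a,\qquad D_A:=\sum_{a\in A\text{ deep}}\mu_a\phi_a,
\end{align}
and define
\begin{align}
f_a:=\begin{cases}(1-S_A)\,\phi_a/D_A&\text{if $a$ is deep},\\ \phi_a&\text{otherwise.}\end{cases}
\end{align}
For Bob we define $m_B$, $R_B$, deep outcomes, $S_B$, $D_B$ and weights $g_b$ by the same formulas, with $\nu_b,y_b,\chi_b$ in place of $\mu_a,x_a,\phi_a$.

\begin{lemma}\label{lem: weights}
The following statements hold for every setting $A$, and their analogs hold for Bob.
\begin{enumerate}
\item[(a)] $S_A\leq1/2$, $D_A>0$, $R_A\geq6$, and $\phi_a,f_a\in[0,R_A]$ for all $a\in A$.
\item[(b)] $\E R_A^{20}\leq N^{20}$.
\item[(c)] There is an event $\Omega_A$ of probability at most $3N^{-47}$ outside of which
\begin{align}
|\phi_a-f_a|\leq2tf_a\quad\text{for all }a\in A,\qquad\text{and}\qquad\sum_{a\in A}\mu_af_a^2\leq26 .
\end{align}
\item[(d)] $\|f_a\|_2\leq1.8$ for all $a\in A$.
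\end{enumerate}
\end{lemma}

By construction $\sum_{a\in A}\mu_af_a=\sum_{b\in B}\nu_bg_b=1$ for all $A$ and $B$. Since $\Loc$ is a closed convex cone, it contains the kernel
\begin{align}
L_{ab}:=\E f_ag_b .
\end{align}
Note also that $f_a=0$ unless $x_a>0$, and $g_b=0$ unless $y_b>0$.

\paragraph{Measuring errors.}
For a kernel $k$ let $\|k\|_*\in[0,\infty]$ be the infimum of $cc'$ over all $c,c'>0$ for which there are random vectors $\xi_a,\zeta_b$ with
\begin{align}
k_{ab}=\E\langle\xi_a,\zeta_b\rangle,\qquad|\xi_a|\leq cf_a,\qquad|\zeta_b|\leq c'g_b .
\end{align}
This quantity is absolutely homogeneous. Rescaling so that $c=c'$ and taking direct sums shows that it is subadditive. Moreover,
\begin{align}
\|L\|_*\leq1,\qquad |k_{ab}|\leq4\|k\|_*,\qquad\|kK\|_*\leq\|k\|_*\,\gamma(K)\label{eq: star}
\end{align}
for kernels $k,K$ with $\|k\|_*<\infty$. The second inequality follows from Lemma~\ref{lem: weights}(d). For the third, replace $\xi_a$ and $\zeta_b$ by $\xi_a\otimes\alpha_a$ and $\zeta_b\otimes\beta_b$, where $K_{ab}=\langle\alpha_a,\beta_b\rangle$.

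The next lemma says that a contribution of deep outcomes on rare events is a small multiple of $T$.

\begin{lemma}\label{lem: rare}
For each $A$ let $\Omega'_A$ be a rare event. Let $\xi_a,\zeta_b$ be random vectors such that
\begin{enumerate}
\item[(i)] $|\xi_a|\leq R_A$, and $\xi_a=0$ unless $\Omega'_A$ occurs and $a$ is deep;
\item[(ii)] $\|\zeta_b\|_2\leq2$, and $\zeta_b=0$ unless $y_b>0$.
\end{enumerate}
Then $\E\langle\xi_a,\zeta_b\rangle=T_{ab}K_{ab}$ for a kernel $K$ with $\gamma(K)\leq1/N$. The same holds with the roles of Alice and Bob exchanged.
\end{lemma}

The last lemma produces local corrections. It is a weighted version of the comparison between factorization norms and local models in \cite{DKLR11}.

\begin{lemma}\label{lem: rounding}
Let $(\xi_a)$ and $(\zeta_b)$ be families of random vectors that are almost surely balanced, with $|\xi_a|\leq f_a$ and $|\zeta_b|\leq g_b$. Then $k_{ab}:=\E\langle\xi_a,\zeta_b\rangle$ is no-signalling and $18L+k\in\Loc$.
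\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop: main}]
\textit{Step 1: The initial error.} We show that
\begin{align}
\|T-L\|_*\leq5t,\qquad\text{and hence}\qquad\|T\|_*\leq2 .\label{eq: initial}
\end{align}
Let $\phi'_a$ be equal to $f_a$ on $\Omega_A$ and to $\phi_a$ elsewhere. Define $\chi'_b$ in the same way, and put $T'_{ab}:=\E\phi'_a\chi'_b$. By Lemma~\ref{lem: weights}(c), we always have $|\phi'_a-f_a|\leq2tf_a$ and $|\chi'_b-g_b|\leq2tg_b$. Writing $\phi_a'\chi_b'-f_ag_b=(\phi_a'-f_a)\chi_b'+f_a(\chi_b'-g_b)$, we get
\begin{align}
\|T'\|_*\leq(1+2t)^2,\qquad\|T'-L\|_*\leq4t+4t^2 .
\end{align}
By \eqref{eq: GG},
\begin{align}
T_{ab}-T'_{ab}=\E(\phi_a-\phi'_a)\chi_b+\E\phi'_a(\chi_b-\chi'_b).
\end{align}
The difference $\phi_a-\phi'_a$ vanishes unless $\Omega_A$ occurs and $a$ is deep, and its modulus is at most $R_A$. The same holds for Bob. Also $\|\chi_b\|_2\leq2$ and $\|\phi'_a\|_2\leq1.8(1+2t)\leq2$. So Lemma~\ref{lem: rare} applies to both terms, and $T-T'=TK$ with $\gamma(K)\leq2/N$.

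Solving this equation entrywise gives $T-T'=T'\sum_{j\geq1}K^j$. Then \eqref{eq: star} yields $\|T-T'\|_*\leq3/N$. Since $4t^2+3/N\leq t$, this proves \eqref{eq: initial}.

\medskip
\textit{Step 2: One correction.} Let $k$ be a no-signalling kernel with $\|k\|_*<1$. We construct a no-signalling kernel $k'$ such that
\begin{align}
3042\,L+k'\in\Loc\qquad\text{and}\qquad\|k-k'\|_*<\frac12 .\label{eq: step}
\end{align}

Choose random vectors with $k_{ab}=\E\langle\xi_a,\zeta_b\rangle$, $|\xi_a|\leq f_a$ and $|\zeta_b|\leq g_b$. Regarding them as elements of an $L^2$ space, we also have $k_{ab}=\langle\alpha_a,\beta_b\rangle$ with \textit{deterministic} vectors of norm at most $2$. In particular $\gamma(k)\leq4$.

We may assume that $(\alpha_a)$ and $(\beta_b)$ are balanced. Indeed, project each $\alpha_a$ onto the span of the $\beta_b$. This preserves $k$ and does not increase norms. Afterwards $\bar\alpha_A-\bar\alpha_{A'}$ lies in this span, and it is orthogonal to every $\beta_b$ because $k$ is no-signalling, so it vanishes. Then project each $\beta_b$ onto the span of the new $\alpha_a$ and argue in the same way. We write $\bar\alpha$ for the common value of the $\bar\alpha_A$.

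Define the random vectors
\begin{align}
X_a:=(\xi_a\otimes u_a)\oplus f_a\alpha_a,\qquad Y_b:=(\zeta_b\otimes v_b)\oplus g_b\beta_b .
\end{align}
They satisfy $|X_a|\leq3f_a$, $|Y_b|\leq3g_b$ and
\begin{align}
\E\langle X_a,Y_b\rangle=\langle u_a,v_b\rangle k_{ab}+L_{ab}k_{ab}=k_{ab}-(T-L)_{ab}\,k_{ab}.\label{eq: XY}
\end{align}
The failure of $(X_a)$ to be balanced is measured by
\begin{align}
\Delta_A:=\sum_{a\in A}\mu_aX_a-(0\oplus\bar\alpha)=\Bigl(\sum_{a\in A}\mu_a\,\xi_a\otimes u_a\Bigr)\oplus\Bigl(\sum_{a\in A}\mu_a(f_a-1)\alpha_a\Bigr).
\end{align}
We always have $|\Delta_A|\leq3+2=5$. Let
\begin{align}
\Omega'_A:=\Omega_A\cup\Bigl\{\Bigl|\sum_{a\in A}\mu_a(\phi_a-1)\alpha_a\Bigr|>2t\Bigr\}.
\end{align}
By Lemma~\ref{lem: typicality}(a), applied to $\alpha_a/2$, and by \eqref{eq: numbers}, this event has probability at most $5N^{-47}$, so it is rare. Outside $\Omega'_A$, the first component of $\Delta_A$ has norm at most $\sqrt{26/n}\leq t$ by \eqref{eq: Bessel} and Lemma~\ref{lem: weights}(c). The second has norm at most $2\sum_a\mu_a|f_a-\phi_a|+2t\leq6t$. Hence $|\Delta_A|\leq7t$ outside $\Omega'_A$.

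We distribute $\Delta_A$ over the deep outcomes by setting
\begin{align}
U_a:=\frac{f_a\,\one\{a\text{ deep}\}}{1-S_A}\,\Delta_A .
\end{align}
Then $\sum_{a\in A}\mu_aU_a=\Delta_A$. Since $S_A\leq1/2$, we have $|U_a|\leq10f_a$ everywhere and $|U_a|\leq14tf_a$ outside $\Omega'_A$. Define $\Omega'_B$ and $V_b$ for Bob in the same way. The families $(X_a-U_a)$ and $(Y_b-V_b)$ are balanced, and they are bounded by $13f_a$ and $13g_b$. Put
\begin{align}
k'_{ab}:=\E\langle X_a-U_a,\,Y_b-V_b\rangle .
\end{align}
As $18\cdot13^2=3042$, Lemma~\ref{lem: rounding} shows that $k'$ is no-signalling and satisfies the first half of \eqref{eq: step}.

For the second half, \eqref{eq: XY} gives
\begin{align}
(k-k')_{ab}=(T-L)_{ab}\,k_{ab}+\E\langle U_a,Y_b\rangle+\E\langle X_a-U_a,V_b\rangle .
\end{align}
We estimate $\|\cdot\|_*$ of each term. The first contributes at most $20t$, by \eqref{eq: star} and \eqref{eq: initial}. In the second we split $U_a$ according to whether $\Omega'_A$ occurs. The part outside $\Omega'_A$ contributes at most $14t\cdot13=182t$. To the other part we apply Lemma~\ref{lem: rare}, with the vectors $\one_{\Omega'_A}U_a/10$ and $Y_b/13$. It equals $130\,TK$ with $\gamma(K)\leq1/N$, and so contributes at most $260/N$ by \eqref{eq: star} and \eqref{eq: initial}. The third term obeys the same two bounds, with the roles of Alice and Bob exchanged. Altogether
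\begin{align}
\|k-k'\|_*\leq384\,t+\frac{520}{N}<\frac12 .
\end{align}

\medskip
\textit{Step 3: Iteration.} The kernel $T$ is no-signalling by the first condition in \eqref{eq: spread}, and $L$ is no-signalling because $(f_a)$ and $(g_b)$ are balanced. So $k^{(0)}:=T-L$ is no-signalling, and $\|k^{(0)}\|_*<6t$. Applying Step 2 repeatedly to rescaled kernels, we obtain no-signalling kernels $k^{(j)}$, $j\geq0$, with
\begin{align}
\|k^{(j)}\|_*<6t\,2^{-j},\qquad 3042\cdot6t\,2^{-j}L+k^{(j)}-k^{(j+1)}\in\Loc .
\end{align}
By \eqref{eq: star}, $k^{(j)}\to0$. We sum over $j$ and use that $\Loc$ is closed. This gives
\begin{align}
36504\,t\,L+T-L\in\Loc .
\end{align}
Finally $36504\,t<1$, so adding $(1-36504\,t)L\in\Loc$ shows that $T\in\Loc$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem: typicality}\label{subsec: lem1}}

\begin{proof}
(a) For both choices of $h$ we have $\E e^{s(h(Z)-1)}\leq e^{\pi s^2}$. For $h=\phi$ this is \eqref{eq: Lipschitz}, and for $h=\chi$ the left-hand side is $\cosh s$.

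We may work in the finite-dimensional span of the $\alpha_a$. Let $\Xi:=\sum_a\mu_a(h(x_a)-1)\alpha_a$ and $\Sigma:=\sum_a\mu_a\alpha_a\alpha_a^{\mathsf T}$. For a fixed vector $z$, inequality \eqref{eq: BL} with $h_a(x)=\exp\bigl((h(x)-1)\langle z,\alpha_a\rangle/n\bigr)$ gives
\begin{align}
\E\,e^{\langle z,\Xi\rangle}\leq\exp\Bigl(\frac\pi n\langle z,\Sigma z\rangle\Bigr).
\end{align}
We combine the components by averaging over $z$, as in \cite{HKZ12}. Take $z=\sqrt{n/(4\pi)}\,Z'$, where $Z'$ is a standard Gaussian vector independent of $G$. The eigenvalues $s_l\geq0$ of $\Sigma$ have sum at most $1$, and therefore
\begin{align}
\E\exp\Bigl(\frac{n|\Xi|^2}{8\pi}\Bigr)\leq\E\exp\Bigl(\frac{\langle Z',\Sigma Z'\rangle}4\Bigr)=\prod_l\Bigl(1-\frac{s_l}2\Bigr)^{-1/2}\leq\Bigl(1-\frac{\tr\Sigma}2\Bigr)^{-1/2}\leq\sqrt2 .
\end{align}
The claim follows from Markov's inequality.

(b) With $h_a(x)=e^{x^2/4}$, inequality \eqref{eq: BL} reads $\E\exp(\frac n4\sum_a\mu_ax_a^2)\leq2^{n/2}$. The probability in question is thus at most $2^{n/2}e^{-n}\leq e^{-n/2}$.

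(c) Let $h_a(x)=1/s$ for $|x|<s$ and $h_a(x)=1$ otherwise. Since $\PP\{|Z|<s\}\leq s$, we have $\E h_a(Z)\leq2$. On the event in question, $\prod_ah_a(x_a)^{n\mu_a}\geq s^{-n/4}$. By \eqref{eq: BL} and Markov's inequality, its probability is at most $2^ns^{n/4}$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem: weights}, \ref{lem: rare} and~\ref{lem: rounding}\label{subsec: lem234}}

\begin{proof}[Proof of Lemma~\ref{lem: weights}]
(a) For Alice, $S_A\leq\sqrt{2\pi}/6<1/2$ because $m_A\leq1$. For Bob, an outcome that contributes to $S_B$ has $0<y_b<m_B$, so $S_B\leq2\cdot\frac14$.

The outcomes with $|x_a|\geq m_A$ have total weight at least $3/4$. In particular $m_A\leq|G|$, that is, $R_A\geq6$. Since $\sum_a\mu_ax_a=0$,
\begin{align}
\sum_{a\in A}\mu_a(x_a)_+=\frac12\sum_{a\in A}\mu_a|x_a|\geq\frac38m_A .
\end{align}
The outcomes that are not deep contribute at most $m_A/6$ to the left-hand side, so
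\begin{align}
\sum_{a\in A\text{ deep}}\mu_ax_a\geq\frac{m_A}6=\frac{|G|}{R_A}.
\end{align}
The same holds for Bob. For Alice we conclude that $D_A\geq\sqrt{2\pi}\,|G|/R_A$, and hence $\phi_a/D_A\leq R_A$. For Bob we use $y_b\leq|G|$ to get $D_B\geq2/R_B$, and hence $\chi_b/D_B\leq R_B$. Together with $\phi_a\leq\sqrt{2\pi}\,|G|\leq R_A$ and $\chi_b\leq2\leq R_B$, this proves (a).

(b) Let $\Lambda:=1/(16m_A)$. Lemma~\ref{lem: typicality}(c) gives $\PP\{\Lambda>s\}\leq s^{-n/4}$ for $s\geq1$, so $\E\Lambda^{40}\leq1+40/(n/4-40)\leq2$. Also $\E|G|^{40}=N(N+2)\cdots(N+38)\leq(2N)^{20}$. As $R_A=96\,|G|\Lambda$, the Cauchy--Schwarz inequality and \eqref{eq: numbers} give
\begin{align}
\E R_A^{20}\leq\sqrt2\cdot96^{20}(2N)^{10}\leq N^{20}.
\end{align}

(c) Let $\Omega_A$ be the event that $|S_A+D_A-1|>t$ or $\sum_a\mu_ax_a^2>4$. By Lemma~\ref{lem: typicality}(a) with $\alpha_a=1$, Lemma~\ref{lem: typicality}(b) and \eqref{eq: numbers}, its probability is at most $3N^{-47}$. If $a$ is not deep, then $\phi_a=f_a$. If $a$ is deep, then
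\begin{align}
\phi_a-f_a=\frac{S_A+D_A-1}{1-S_A}\,f_a .
\end{align}
Outside $\Omega_A$ this gives $|\phi_a-f_a|\leq2tf_a$, and thus $f_a\leq\phi_a/(1-2t)$. It follows that $\sum_a\mu_af_a^2\leq8\pi/(1-2t)^2\leq26$. For Bob the last bound holds because $\chi_b\leq2$.

(d) By (a), (b) and (c),
\begin{align}
\|f_a\|_2\leq\frac{\|\phi_a\|_2}{1-2t}+\bigl(\E R_A^4\bigr)^{1/4}\,\PP(\Omega_A)^{1/4}\leq\frac{\sqrt\pi}{1-2t}+N^{-9}\leq1.8 .
\end{align}
For Bob, $\sqrt\pi$ is replaced by $\sqrt2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: rare}]
We first factorize $1/T$ across a hyperplane. Let $\theta>0$, and let $e,u,v$ be unit vectors in $\R^N$ with
\begin{align}
\langle u,e\rangle\geq\theta,\qquad\langle v,e\rangle\leq0 .\label{eq: separated}
\end{align}
Then
\begin{align}
2\bigl(1-\langle u,v\rangle\bigr)=|u-v|^2=\theta^2+2\theta\bigl(\langle u,e\rangle-\theta\bigr)-2\theta\langle v,e\rangle+|u-\theta e-v|^2 .\label{eq: expand}
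\end{align}
Equip $(0,\infty)\times\R^N$ with the product of the probability measure $\theta^2e^{-\theta^2s}ds$ and the standard Gaussian measure. We regard the complex $L^2$ space of this measure as a real Hilbert space, and define in it
\begin{align}
\Phi_{\theta,e}(u)(s,z)&:=\exp\Bigl(-2s\theta\bigl(\langle u,e\rangle-\theta\bigr)+i\sqrt{2s}\,\langle z,u-\theta e\rangle\Bigr),\\
\Phi'_{\theta,e}(v)(s,z)&:=\exp\Bigl(2s\theta\langle v,e\rangle+i\sqrt{2s}\,\langle z,v\rangle\Bigr).
\end{align}
Both vectors have norm at most $1$ by \eqref{eq: separated}. Integrating first over $z$ and using \eqref{eq: expand}, we obtain
\begin{align}
\frac2{\theta^2}\bigl\langle\Phi_{\theta,e}(u),\Phi'_{\theta,e}(v)\bigr\rangle=2\int_0^\infty e^{-s|u-v|^2}\,ds=\frac1{1-\langle u,v\rangle}.\label{eq: division}
\end{align}
We set $\Phi_{\theta,e}(u):=0$ if $\langle u,e\rangle<\theta$, and $\Phi'_{\theta,e}(v):=0$ if $\langle v,e\rangle>0$.

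Now let $e:=G/|G|$. For $j\geq1$ put $\theta_j:=1/(j+1)$ and $\Omega_{A,j}:=\Omega'_A\cap\{j<R_A\leq j+1\}$. These events partition $\Omega'_A$. Define
\begin{align}
K^{(j)}_{ab}:=\frac{2}{\theta_j^2}\,\E\bigl\langle\one_{\Omega_{A,j}}\,\xi_a\otimes\Phi_{\theta_j,e}(u_a),\ \zeta_b\otimes\Phi'_{\theta_j,e}(v_b)\bigr\rangle .
\end{align}
If $\one_{\Omega_{A,j}}\xi_a\neq0$, then $a$ is deep, so $\langle u_a,e\rangle>1/R_A\geq\theta_j$. If $\zeta_b\neq0$, then $\langle v_b,e\rangle<0$. Hence \eqref{eq: division} gives
\begin{align}
T_{ab}K^{(j)}_{ab}=\E\bigl(\one_{\Omega_{A,j}}\langle\xi_a,\zeta_b\rangle\bigr).\label{eq: TKj}
\end{align}
By Lemma~\ref{lem: weights}(b) and Markov's inequality,
\begin{align}
\PP(\Omega_{A,j})\leq\min\bigl\{N^{-40},(N/j)^{20}\bigr\}\leq N^{-10}j^{-10},
\end{align}
where we bounded the minimum by the geometric mean. The definition of $K^{(j)}$ is a factorization through an $L^2$ space, so
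\begin{align}
\gamma(K^{(j)})\leq2(j+1)^2\cdot(j+1)N^{-5}j^{-5}\cdot2\leq32\,N^{-5}j^{-2}.
\end{align}
Thus $K:=\sum_{j\geq1}K^{(j)}$ converges, and $\gamma(K)\leq64N^{-5}\leq1/N$. Summing \eqref{eq: TKj} over $j$ proves the claim. When the roles of Alice and Bob are exchanged, we use $e=-G/|G|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: rounding}]
Fix $G$. We apply Grothendieck's inequality to the vectors $\xi_a/f_a$ and $\zeta_b/g_b$, with the convention $0/0=0$. This gives random signs on an auxiliary finite probability space, with expectation $\E'$, such that
\begin{align}
\langle\xi_a,\zeta_b\rangle=2\,\E'\bigl(f_a\varepsilon_a\cdot g_b\varepsilon'_b\bigr).\label{eq: signs}
\end{align}
Choose one setting $A_0$ of Alice, and define a linear map on real families by
\begin{align}
(\Pi r)_a:=r_a+(\bar r_{A_0}-\bar r_A)f_a,\qquad a\in A .
\end{align}
It maps every family to a balanced one and leaves balanced families unchanged. Define $\Pi'$ for Bob in the same way. The left-hand side of \eqref{eq: signs} is a no-signalling kernel, so $\Pi\otimes\Pi'$ leaves it unchanged. Hence
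\begin{align}
\langle\xi_a,\zeta_b\rangle=2\,\E'(r_ar'_b),\qquad r:=\Pi(f\varepsilon),\quad r':=\Pi'(g\varepsilon').
\end{align}
The families $r$ and $r'$ are balanced, with $|r_a|\leq3f_a$ and $|r'_b|\leq3g_b$. Therefore the kernel
\begin{align}
18f_ag_b+\langle\xi_a,\zeta_b\rangle=\E'\bigl[(3f_a+r_a)(3g_b+r'_b)+(3f_a-r_a)(3g_b-r'_b)\bigr]
\end{align}
belongs to $\Loc$. Its left-hand side is an integrable function of $G$, and $\Loc$ is a closed convex cone, so $18L+k\in\Loc$. As an average of no-signalling kernels, $k$ is no-signalling.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: three}\label{subsec: three}}

\begin{proof}
Suppose that such a state is Bell local. We use only POVMs with rank-one elements, so that every outcome determines a ray in $\C^d$. By antisymmetry, two different parties obtain the same ray with probability zero. For each finite collection of POVMs there is therefore a deterministic strategy in which no ray is selected by two different parties.

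By compactness of products of finite sets, there is one such strategy for all rank-one POVMs simultaneously. Let $\mathcal R_j$ be the set of rays that party $j$ selects. The sets $\mathcal R_1,\mathcal R_2,\mathcal R_3$ are pairwise disjoint, and each contains an outcome of every rank-one POVM.

It follows that $I/d$ is not in the convex hull of the projections onto rays outside $\mathcal R_j$. By the separation theorem in finite dimension, there is a traceless Hermitian matrix $Q_j\neq0$ with $\langle\psi|Q_j|\psi\rangle\leq0$ for every ray $\C\psi\notin\mathcal R_j$. Hence
\begin{align}
\emptyset\neq O_j:=\{\C\psi:\langle\psi|Q_j|\psi\rangle>0\}\subset\mathcal R_j .
\end{align}
By the Toeplitz--Hausdorff theorem, the points $(\langle\psi|Q_1|\psi\rangle,\langle\psi|Q_2|\psi\rangle)$ with $\|\psi\|=1$ form a convex subset of $\R^2$. Since $O_1\cap O_2=\emptyset$, it does not meet the open positive quadrant. Separating these two convex sets, we find $s_1,s_2\geq0$, not both zero, with $s_1Q_1+s_2Q_2\leq0$. This matrix is traceless, so it vanishes. Thus $Q_2$ is a negative multiple of $Q_1$. For the same reason $Q_3$ is a negative multiple of $Q_1$. Then $O_2=O_3$, which contradicts $\mathcal R_2\cap\mathcal R_3=\emptyset$.
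\end{proof}

\section{Summary and Conclusions\label{sec: conclusion}}

We have shown that, above an absolute dimension, no Werner state violates a Bell inequality. This includes the antisymmetric state, although it is steerable in both directions and can be filtered to a singlet. The result extends from $\rho=I/d$ to every density matrix with sufficiently small norm, also in infinite dimension, and it has no analog for three parties. The local model is obtained from an unnormalized Gaussian model by a convergent sequence of corrections, each controlled by the same vector-valued typicality estimate. What remains open is the value of the critical dimension $d_*$, and in particular whether the antisymmetric state of two qutrits is Bell local.

\end{document}
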